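\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\p}{\partial}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Rm}{\mathrm{Rm}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{The Weyl problem for static vacuum Einstein metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a global existence theorem for the Dirichlet problem for the static vacuum Einstein equations, with no assumption of smallness or symmetry: every static metric $\pm u^2dt^2+\gamma$ of positive scalar curvature on $\R\times S^2$ bounds a static vacuum metric on $\R\times B^3$ with mean convex boundary. The set of such solutions is compact. For constant $u$ this is the Weyl embedding theorem. For axisymmetric data we also solve the asymptotically flat exterior problem under the same hypothesis.
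\end{abstract}

\maketitle

\section{Introduction}

A static vacuum Einstein metric on a $3$-manifold $M$ is a pair $(g,u)$, $u>0$, with
\begin{equation}\label{stat}
u\,\Ric_g=D^2u,\qquad \Delta_g u=0 .
\end{equation}
Equivalently, $\pm u^2dt^2+g$ is Ricci-flat. Bartnik's definition of quasi-local mass \cite{Ba} led him to conjecture that \eqref{stat} has a unique asymptotically flat solution with any prescribed metric $\gamma$ and positive mean curvature on the boundary $\Sigma\simeq S^2$. Anderson \cite{A3} showed that this fails when the mean curvature is small, and asked where a global theory can hold. As one of the few geometric problems which do have such a theory he cites the Weyl problem, solved by Nirenberg \cite{Ni} and Pogorelov \cite{Po}: every metric of positive Gauss curvature on $S^2$ bounds a convex body in $\R^3$.

Most existence results for \eqref{stat} with boundary are perturbative. They treat data close to those of a Euclidean domain \cite{Mi,AH2}, of a Schwarzschild sphere \cite{AAEH}, or of another non-degenerate solution \cite{AH1}. There are also degree-theoretic results, in which the mean curvature is prescribed only up to an undetermined factor, see \cite{AK} and \cite[Remark 3.9]{A3}. The problem on bounded domains is studied in \cite{A2}.

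In this paper we prescribe, in place of the mean curvature, the variable conjugate to it in the Hamiltonian, namely the lapse $u$. This is the Dirichlet problem, in which the whole boundary metric $\pm u^2dt^2+\gamma$ is given. It is not elliptic, see \cite{A1} and \cite[Remark 4.3]{A3}. We show that it nevertheless has a global existence theory whenever this boundary metric has positive scalar curvature, that is, when
\begin{equation}\label{psc}
-\Delta_\gamma u+K_\gamma u>0 .
\end{equation}

\begin{theorem}\label{main}
Let $\gamma$ be a smooth metric and $u$ a smooth positive function on $S^2$ satisfying \eqref{psc}. Then there is a smooth static vacuum Einstein metric on the closed $3$-ball with boundary values $(\gamma,u)$ and positive boundary mean curvature.
\end{theorem}

If $u$ is constant on the boundary, it is constant inside and $g$ is flat. So Theorem \ref{main} extends the Weyl embedding theorem from flat space to curved vacuum space-times. The inequality \eqref{psc} cannot be weakened to a non-strict one, because there are smooth metrics with $K_\gamma\ge0$ and no $C^3$ isometric embedding in $\R^3$, see \cite{Ia}. The metrics $\gamma$ which occur in the theorem are those with $\lambda_1(-\Delta+K)>0$, the class considered in \cite{MS}, and $K_\gamma$ may change sign. In Riemannian signature, the theorem says that every warped product metric $u^2d\theta^2+\gamma$ of positive scalar curvature on $S^1\times S^2$ bounds a Ricci-flat metric on $S^1\times B^3$.

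The main step is an a priori estimate. Unlike the compactness theorem for Bartnik data \cite[Theorem 3.3]{A3}, which needs an outer-minimizing boundary, it assumes nothing about the solutions away from $\Sigma$.

\begin{theorem}\label{cpt}
Let $(g_i,u_i)$ be smooth static vacuum Einstein metrics on the closed $3$-ball with positive boundary mean curvature. Suppose that their boundary values converge smoothly to a pair $(\gamma,u)$, $u>0$, satisfying \eqref{psc}. Then a subsequence converges smoothly, up to the boundary, modulo diffeomorphisms which fix the boundary pointwise.
\end{theorem}

For the exterior problem we obtain the same existence statement in the class of Weyl metrics, which is the setting of \cite[\S4]{A3}.

\begin{theorem}\label{ext}
Let $(\gamma,u)$ be as in Theorem \ref{main}, and invariant under an effective circle action. Then $(\gamma,u)$ are the boundary values of a smooth, axisymmetric, asymptotically flat static vacuum Einstein metric on the complement of a ball in $\R^3$, with $u\to1$ at infinity and positive boundary mean curvature.
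\end{theorem}

For example, every positively curved sphere of revolution bounds an exterior solution in which it is an equipotential, with any prescribed value of $u$. This is the relativistic form of the conductor problem which motivated Bartnik's conjectures. We do not prove uniqueness in either theorem, and the exterior problem without symmetry remains open.

The starting point is that \eqref{psc} forces the boundary to be strictly convex in the conformal metric $u^2g$, which has non-negative Ricci curvature. This bounds the ambient curvature and rules out collapse. The difficulty is to bound the second fundamental form. The usual estimates for the Weyl problem involve derivatives of the ambient curvature, and here these depend on the unknown shape of the boundary. We break the circle with a H\"older estimate for the normal which needs only bounded curvature. Its proof follows Heinz \cite{He}, see also \cite{Sc}, in using conformal parameters for the second fundamental form. As in Lu's work on the Weyl problem in a fixed Riemannian manifold \cite{Lu}, the Shi--Tam inequality supplies the energy bound. The use of degree theory on the moduli space is due to Anderson \cite{A1,A2,AK}. The role of a convexity condition in the local theory of Dirichlet data was pointed out by Witten \cite{Wi} and by An and Anderson \cite{AA}.

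In \S2 we recast the Dirichlet problem as a Fredholm problem. Theorems \ref{cpt} and \ref{main} are proved in \S3, and Theorem \ref{ext} in \S4. The Appendix, \S5, contains the two-dimensional estimate used in \S3.

\section{Local behavior}

Put $\nu=\log u$, $h=u^2g$ and $\sigma=u^2\gamma$. It is well known that \eqref{stat} is equivalent to
\begin{equation}\label{conf}
\Ric_h=2\,d\nu\otimes d\nu,\qquad \Delta_h\nu=0 .
\end{equation}
From now on geometric quantities refer to $h$ and $\sigma$. In \S2 and \S3, $M$ is the closed unit ball and $\Sigma=\p M$. Let $N$ be the outward unit normal, $A=\nabla N$, $H=\tr A$ and $n=N(\nu)$. Let $K$ be the Gauss curvature of $\sigma$, and write $d^T$ for the differential along $\Sigma$. Condition \eqref{psc} becomes
\begin{equation}\label{k}
k:=K-|d^T\nu|^2=u^{-3}(-\Delta_\gamma u+K_\gamma u)>0 .
\end{equation}
By \eqref{conf}, the sectional curvature of $T\Sigma$ is $|d^T\nu|^2-n^2$. So the Gauss and Codazzi equations are
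\begin{equation}\label{GC}
\det A=k+n^2,\qquad \dv A-dH=2n\,d^T\nu .
\end{equation}

\begin{lemma}\label{convex}
If $k>0$, then $A$ is definite and $|H|\ge2\sqrt{k+n^2}$. Moreover $A>0$ if and only if $\Sigma$ has positive mean curvature with respect to $g$.
\end{lemma}

\begin{proof}
The first statement follows from \eqref{GC}. The mean curvature with respect to $g$ is $u(H-2n)$, and this has the sign of $H$.
\end{proof}

Fix $m\ge5$ and $\tau\in(0,1)$. Let $\cE$ be the space of $C^{m,\tau}$ solutions on $M$, modulo $C^{m+1,\tau}$ diffeomorphisms fixing $\Sigma$ pointwise. We use the following theorem of Anderson \cite{A2}. It is the $O(2)$-invariant case, on $S^1\times M$, of the structure theorem of \cite{A1} for Einstein metrics on compact manifolds $X$ with $\pi_1(X,\p X)=0$.

\begin{theorem}[Anderson]\label{mfd}
The space $\cE$ is a smooth Banach manifold. It is parametrized locally by the solutions whose $4$-metric is in Bianchi gauge with respect to a nearby background. These form a submanifold of the space of $C^{m,\tau}$ pairs, whose tangent space is the kernel of the linearized Einstein and gauge operators.
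\end{theorem}

Let $\cE^+\subset\cE$ be the open set where $k>0$ and $A>0$. The map to $(\sigma,\nu|_\Sigma)$ fails to be Fredholm because, by \eqref{GC}, $K$ is one derivative smoother than the curvature of a general $C^{m,\tau}$ metric. We therefore record $\sigma$ by its conformal class, curvature form and area:
\[
\Pi(h,\nu)=\bigl([\sigma],\ K\,dv_\sigma,\ |\Sigma|_\sigma,\ \nu|_\Sigma\bigr).
\]
The target is the product of the $C^{m,\tau}$ conformal classes, the $C^{m-1,\tau}$ two-forms with integral $4\pi$, the positive reals, and $C^{m,\tau}(\Sigma)$. The map $\Pi$ is smooth, since $K=\det A-n^2+|d^T\nu|^2$ depends only on the $1$-jet of $(h,\nu)$. No information is lost, since conformal metrics on $S^2$ with the same curvature form differ by a constant factor.

\begin{proposition}\label{fred}
Let $\sigma_0$ be a smooth metric of constant curvature $1$ on $\Sigma$. There is exactly one point $e_0\in\cE^+$ with boundary values $(\sigma_0,0)$, and $D\Pi$ is an isomorphism at $e_0$. On the component $\cE_0$ of $\cE^+$ containing $e_0$, the map $\Pi$ is Fredholm of index $0$.
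\end{proposition}

\begin{proof}
If $\nu=0$ on $\Sigma$, then $\nu\equiv0$ and $h$ is flat. By Liebmann's theorem the developing map takes $\Sigma$ isometrically onto a unit sphere, so it is an isometry onto the unit ball. Isometries of the sphere extend to the ball, so $e_0$ is unique.

A linearized solution at $e_0$ consists of a harmonic function $\dot\nu$ and a tensor $\dot h$ with vanishing linearized curvature. Thus $\dot h=\mathcal L_Yh$. Hence $T_{e_0}\cE$ is parametrized by $\dot\nu|_\Sigma\in C^{m,\tau}$ and by $Y|_\Sigma=Y^T+fN\in C^{m+1,\tau}$ modulo Euclidean Killing fields. The components of $D\Pi$ are
\[
(\mathcal L_{Y^T}\sigma_0)^\circ,\qquad (\dv Y^T-\Delta f)\,dv_{\sigma_0},\qquad 2\int_\Sigma f,\qquad \dot\nu|_\Sigma ,
\]
where $\circ$ denotes the trace-free part. On $S^2$ the first operator is onto and has a $6$-dimensional kernel. Given $Y^T$, any values of the next two components determine a unique $f$. Since the Killing fields also form a $6$-dimensional space, $D\Pi$ is an isomorphism.

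Now take any point of $\cE^+$. The gauged linearized equations have principal part $(\Delta\dot h,\Delta\dot\nu)$. The Bianchi gauge operator of the $4$-metric has principal part $\dv\dot h-\frac12d\tr\dot h$, as the terms in $\dot\nu$ cancel. We claim that the gauge condition and the linearizations of $[\sigma]$, $K\,dv_\sigma$ and $\nu|_\Sigma$ are elliptic boundary conditions.

Freeze coefficients, and consider a solution of the homogeneous problem on the half-space $t\ge0$ proportional to $e^{i\xi\cdot x-|\xi|t}$, $\xi\ne0$. The Dirichlet condition gives $\dot\nu=0$. The gauge condition holds for all $t$, so $\dot h$ has zero linearized Ricci curvature. In dimension $3$ its whole linearized curvature then vanishes. So $\dot h=\mathcal L_Y\delta$, with $Y=Y^T+fN$ proportional to the same exponential. The tangential part of $\dot h$ is a multiple of $\xi\odot Y^T$. It is pure trace, which forces $Y^T=0$. Then $\dot A=f\,\xi\otimes\xi$, and the condition on $K\,dv_\sigma$ reads $f\,A^{-1}(\xi,\xi)\det A=0$. As $A$ is definite, $f=0$. This proves the claim.

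By the Schauder estimates, $D\Pi$ has finite-dimensional kernel and closed range. The index of such operators is locally constant, and it is $0$ at $e_0$.
\end{proof}

\section{Global behavior}

Let the data $(\sigma,\nu|_\Sigma)$ range over a $C^\infty$-compact set of pairs with $k>0$. Let $(h,\nu)$ be any smooth solution of \eqref{conf} with such data and with $A>0$. The positive constants $c$, $C$ below depend only on this compact set.

\begin{lemma}\label{grad}
We have $|\nabla\nu|+|\Rm|\le C$ on $M$, and $\int_\Sigma H\le C$.
\end{lemma}

\begin{proof}
Since $\Ric\ge0$, the function $|\nabla\nu|^2$ is subharmonic, so it attains its maximum at a point of $\Sigma$. We may assume that $|n|\ge1$ there. The tangential derivative of $n^2+|d^T\nu|^2$ vanishes at this point, so $|d^Tn|\le C$. Also
\[
0\le\tfrac12N|\nabla\nu|^2=-n(\Delta_\sigma\nu+Hn)+\langle d^Tn,d^T\nu\rangle-A(d^T\nu,d^T\nu).
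\]
As $A>0$ and $H\ge2|n|$, we obtain $2|n|^3\le C|n|+C$. This bounds $\nabla\nu$, hence $\Ric$, hence $\Rm$.

The metric $h$ has non-negative scalar curvature, and $H,K>0$. By the Shi--Tam inequality \cite{ST}, $\int_\Sigma H$ is at most the total mean curvature of the convex embedding of $\sigma$ in $\R^3$. This is at most $4\pi\,\mathrm{diam}(\Sigma,\sigma)$.
\end{proof}

Write $d_M$ for the distance in $(M,h)$ and $d_\Sigma$ for the distance in $(\Sigma,\sigma)$. By strict convexity, shortest paths in $M$ are geodesics which meet $\Sigma$ at most at their ends. The next lemma rules out collapse. It combines a second variation argument of Frankel type with a filling argument in the style of Gromov.

\begin{lemma}\label{noncol}
The following estimates hold.
\begin{enumerate}
\item[(a)] $d_M(x,y)\ge c\,d_\Sigma(x,y)^2$ for $x,y\in\Sigma$.
\item[(b)] $\mathrm{diam}\,M\le C$, and every ball of radius $r\le1$ has volume at least $cr^3$.
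\item[(c)] The holonomy of a loop of length $\ell$ in $M$ is a rotation through an angle at most $C\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\psi(x,y)=|x-y|^2$, using the standard inclusion $\Sigma\subset\R^3$. The ratio $d_M/\psi$ tends to infinity at the diagonal, so it attains its minimum $\mu$ at some $x\neq y$. Let $T$ be the unit tangent of a shortest geodesic from $x$ to $y$. By the first variation formula, the components of $T$ tangent to $\Sigma$ at the two ends are at most $C\mu$. So we may assume that $\langle T,N\rangle\le-\frac12$ at $x$ and $\langle T,N\rangle\ge\frac12$ at $y$.

Let $E_1,E_2$ be parallel orthonormal fields normal to $T$. Put $V_i=E_i+f_iT$, with $f_i$ affine and chosen so that $V_i$ is tangent to $\Sigma$ at both ends. Then $|V_i|\le2$. Also $\sum_iA(V_i,V_i)\ge H$ at each end, because the projection $T\Sigma\to T^\perp$ is a contraction. Vary the geodesic in the direction $V_i$, moving its ends along geodesics of $\Sigma$. The lengths $L_i$ satisfy
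\[
\sum_iL_i''(0)\le-\int\Ric(T,T)-\tfrac12\bigl(H(x)+H(y)\bigr)\le-2\min\sqrt k .
\]
On the other hand $L_i-\mu\psi$ has a minimum at $0$, so $L_i''(0)\ge-C\mu$. Hence $\mu\ge c$.

(b) Since $\Ric\ge0$, every point lies within distance $2/\min H$ of $\Sigma$. This bounds the diameter. By (a) there is $L\le C$ with $|x-y|\le\frac1{10}+L\,d_M(x,y)$ on $\Sigma$. The functions
\[
F^i(z)=\min_{x\in\Sigma}\bigl(x^i+L\,d_M(z,x)\bigr),\qquad i=1,2,3,
\]
are $L$-Lipschitz on $M$ and satisfy $|F^i-x^i|\le\frac1{10}$ on $\Sigma$. By degree, $F(M)$ contains the ball of radius $\frac12$. So $\vol M\ge c$, and a point $z_0\in F^{-1}(0)$ has $d_M(z_0,\Sigma)\ge c$. The Bishop--Gromov inequality holds on $M$ by convexity, and gives (b).

(c) We may assume that $\ell$ is small. Let $d=d_M(\cdot,\Sigma)$. Since $A>0$ and the curvature is bounded, Hessian comparison gives $D^2d\le Cd$ in the support sense. For any $\epsilon>0$, Riemannian convolution \cite{GW} gives a smooth $f$, equal to $d$ near $\Sigma$, with
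\[
|f-d|\le\epsilon,\qquad |\nabla f|\le2,\qquad D^2f\le Cf+\epsilon .
\]
Integrating the last inequality along a geodesic from $z$ to $z_0$ gives $f(z_0)\le C(|f(z)|+|\nabla f(z)|+\epsilon)$. So for small $\epsilon$ there is a uniform $c_1>0$ such that $|\nabla f|\ge c_1$ on $\{f\le c_1\}$.

The gradient flow of $f$ therefore moves $M$ into $\{f\ge c_1\}$ in bounded time, and it stretches lengths by a bounded factor. During this time the loop sweeps out area at most $C\ell$. On $\{f\ge c_1\}$ the injectivity radius is bounded below, by (b) and \cite{CGT}, so the final loop bounds a disc of area at most $C\ell^2$. Since the curvature is bounded, (c) follows.
\end{proof}

By \eqref{GC} and Lemma \ref{grad}, the tensor $A$ satisfies the hypotheses of Proposition \ref{cod}(a) in the Appendix. So there is a uniform $\alpha\in(0,1)$ such that
\begin{equation}\label{morrey}
\int_{B_r}H\le Cr^{1+\alpha}
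\end{equation}
for every disc $B_r\subset\Sigma$ of radius $r$. We use this to show that $n$ is H\"older continuous.

Fix $o\in\Sigma$ and use normal coordinates $x$ for $\sigma$ at $o$. Let $Y$ be the section of $TM|_\Sigma$ obtained by transporting $-N(o)$ along the radial geodesics of $\Sigma$ with the connection of $h$. The curvature bound gives $|\nabla Y|\le C|x|$. Let $q=\langle Y,\cdot\rangle|_{T\Sigma}$.

\begin{lemma}\label{normal}
There are uniform constants $r_0,\ell_0>0$ with the following properties.
\begin{enumerate}
\item[(a)] On $B_{r_0}(o)$, the angle between $Y$ and $-N$ is at most $\pi/6$, and $\|q\|_{C^\alpha}\le C$.
\item[(b)] No geodesic of $M$ of length at most $\ell_0$ leaves $\Sigma$ within angle $\pi/6$ of $-N$ and returns to $\Sigma$ within angle $\pi/6$ of $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $r_*$ be the largest radius, not exceeding a quarter of the injectivity radius of $\sigma$, for which the angle bound holds on $B_{r_*}(o)$ for every $o$. A geodesic of length $2r_*$ consists of two of length $r_*$, so the angle is at most $\pi/3$ on $B_{2r_*}(o)$. There
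\[
\p_jq_i=-\langle Y,N\rangle A_{ij}+O(1),
\]
and the first term is positive definite. Lemma \ref{mono} and \eqref{morrey}, applied on all small discs, give $[q]_{C^\alpha(B_{r_*})}\le C$. Now $q(o)=0$, and $|q|$ is the sine of the angle. So if the angle reaches $\pi/6$, then $Cr_*^\alpha\ge\frac12$. In either case $r_*\ge c$.

(b) Suppose that such a geodesic runs from $x$ to $y$. Transport along it takes $-N(x)$ to within $\pi/3$ of $N(y)$. By Lemma \ref{noncol}(a), $d_\Sigma(x,y)\le C\sqrt{\ell_0}$. If this is at most $r_0$, transport back along a shortest geodesic of $\Sigma$ takes $N(y)$ to within $\pi/6$ of $N(x)$. The holonomy of the resulting loop moves $N(x)$ by at least $\pi/2$. For small $\ell_0$ this contradicts Lemma \ref{noncol}(c).
\end{proof}

\begin{lemma}\label{holder}
We have $\|n\|_{C^\alpha(\Sigma)}\le C$.
\end{lemma}

\begin{proof}
Let $\Phi(x,t)=\exp_x(tY(x))$. The Jacobi field $\p_i\Phi$ has initial value $\p_i$ and initial derivative $\nabla_iY$. So, as long as $\Phi$ is defined,
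\begin{equation}\label{pull}
\Phi^*h=\sigma+q\otimes dt+dt\otimes q+dt^2+O(t).
\end{equation}
Put $U_s=\{0\le t\le s(r^2-|x|^2)\}$. We claim that $\Phi$ is defined on $U_1$ for a uniform $r>0$.

For small $s$, $\Phi$ maps $U_s\cap\{t>0\}$ into the interior of $M$. Suppose that this first fails at some $s\le1$. Then the image of the upper boundary of $U_s$ touches $\Sigma$ tangentially at a point $y=\Phi(x,t)$ with $0<t\le r^2$. That boundary has slope at most $2r$. By \eqref{pull} and Lemma \ref{normal}(a) it follows that $\p_t\Phi=N(y)+O(r^\alpha)$ at $y$. For small $r$ this contradicts Lemma \ref{normal}(b), which proves the claim.

The function $v=\nu\circ\Phi$ has bounded gradient on $U_1$, and its values on $\{t=0\}$ are bounded in $C^2$. It solves a uniformly elliptic equation $\dv(a\nabla v)=0$. By \eqref{pull}, $|a(z)-a(z')|\le C|z-z'|^\alpha$ whenever $z'\in\{t=0\}$. Write the equation as
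\[
\dv\bigl(a(z')\nabla v\bigr)=\dv\bigl((a(z')-a)\nabla v\bigr).
\]
The Campanato estimate on half-balls centered at $z'$ shows that the mean of $|\nabla v-\nabla v(z')|^2$ over the half-ball of radius $\varrho$ is at most $C\varrho^{2\alpha}$. This holds for all $z'\in\{t=0\}$ with $|z'|\le r/2$. Comparing overlapping half-balls, we find that $\nabla v|_{t=0}$ is bounded in $C^\alpha$ near $o$. Finally, $\p_tv=\langle q,d^T\nu\rangle-n\sqrt{1-|q|^2}$ at $t=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cpt}]
For large $i$ we have $k>0$, and so $A>0$ by Lemma \ref{convex}. Thus the estimates above apply. By Lemma \ref{holder}, $\det A=k+n^2$ is bounded in $C^\alpha$. Proposition \ref{cod}(b) now gives a uniform $\theta\in(0,\alpha)$ with
\[
\|A\|_{C^\theta}\le C,\qquad A\ge c\,\sigma .
\]
Since $H^2/4=k+n^2+\frac12|A^\circ|^2$, the Codazzi equation can be written
\begin{equation}\label{sys}
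\dv A^\circ-H^{-1}\langle A^\circ,\nabla A^\circ\rangle=H^{-1}d^T(k+n^2)+2n\,d^T\nu .
\end{equation}
This is a uniformly elliptic first order system for $A^\circ$. Indeed, a null vector of its symbol at $\xi$ corresponds to a variation $\dot A=f\,\xi\otimes\xi$ preserving $\det A$, and then $f=0$. By the Schauder estimates,
\begin{equation}\label{An}
\|A\|_{C^{1,\theta}}\le C\bigl(1+\|n\|_{C^{1,\theta}}\bigr).
\end{equation}

The focal distance of $\Sigma$ is now bounded below, and by Lemma \ref{normal}(b) there are no short chords normal to $\Sigma$ at both ends. So the boundary injectivity radius is bounded below. In the resulting collar $h$ is uniformly equivalent to a product metric. Short loops there contract through short loops, so by the curvature bound they cannot be geodesic loops. Outside the collar the injectivity radius is bounded below by \cite{CGT}.

We can therefore apply the harmonic radius estimate of \cite[\S3]{AKKLT}. It states that bounds on the Ricci curvatures of $M$ and $\Sigma$, on the injectivity radii, and on the Lipschitz norm of $H$ give harmonic and boundary harmonic charts of uniform size in which $h$ is bounded in $C^{1,\theta}$. Put $L=1+\sup|\nabla A|$ and apply this to the rescaled metric $Lh$. In a chart centered at $x\in\Sigma$, the harmonic function $\sqrt L\,(\nu-\nu(x))$ is bounded, and its boundary values are bounded in $C^{2,\theta}$. So it is bounded in $C^{2,\theta}$ on a smaller chart. Its normal derivative is $n$. Scaling back gives $\|n\|_{C^{1,\theta}}\le CL^{(1+\theta)/2}$. By \eqref{An}, $L\le CL^{(1+\theta)/2}$, and so $L\le C$.

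Thus $h$ is bounded in $C^{1,\theta}$ and $\nu$ in $C^{2,\theta}$, in charts of uniform size. Suppose that $\nu$ is bounded in $C^{j,\theta}$ and $h$ in $C^{j-1,\theta}$, with $j\ge2$. Then $\Ric$ and $n$ are bounded in $C^{j-1,\theta}$, and so is $H$, by \eqref{sys}. In boundary harmonic coordinates $h$ solves an elliptic boundary value problem with data $\Ric$, $\sigma$ and $H$, see \cite[\S2]{AKKLT}. So $h$ is bounded in $C^{j,\theta}$, and then $\nu$ is bounded in $C^{j+1,\theta}$. By induction all derivatives are bounded.

Hence a subsequence converges smoothly after pull-back by diffeomorphisms $\phi_i$ of $M$. The maps $\phi_i|_\Sigma$ are isometries between two convergent sequences of metrics, so they subconverge smoothly. After composing with the inverses of a convergent sequence of extensions of these maps, we may assume that $\phi_i|_\Sigma=\mathrm{Id}$.
\end{proof}

The same induction shows that every point of $\cE^+$ with smooth boundary values has a smooth representative.

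\begin{proof}[Proof of Theorem \ref{main}]
Let $(\sigma,\nu)$ be data on $\Sigma$ with $k>0$. The data $(\sigma,t\nu)$, $0\le t\le1$, also have $k>0$. By uniformization, $\sigma=e^{2f}\sigma_0$ with $\sigma_0$ of curvature $1$. The metric $e^{2tf}\sigma_0$ has curvature $e^{-2tf}(1-t+te^{2f}K)>0$. So there is a path $\Gamma$ of smooth data with $k>0$ from $(\sigma_0,0)$ to $(\sigma,\nu)$. We regard $\Gamma$ as a path in the target of $\Pi$.

By Theorem \ref{cpt}, the set $\Pi^{-1}(\Gamma)\cap\cE_0$ is compact. Fredholm maps are locally proper, so this set has an open neighborhood $U\subset\cE_0$ such that $\Pi$ is proper on $\overline U$. The closed set $\Pi(\p U)$ does not meet $\Gamma$. Hence the mod $2$ degree \cite{Sm} of $\Pi|_U$ is defined and constant along $\Gamma$. By Proposition \ref{fred} it equals $1$ at $(\sigma_0,0)$. So $(\sigma,\nu)$ is attained by a point of $\cE^+$. This point has a smooth representative, and its boundary is mean convex by Lemma \ref{convex}.
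\end{proof}

\section{Weyl metrics}

For an exterior solution the boundary is concave rather than convex, and Lemmas \ref{grad} and \ref{noncol} are not available. With axial symmetry there is a direct substitute.

We recall Weyl's construction, see \cite[\S4]{A3}. Let $(\rho,z,\varphi)$ be cylindrical coordinates on $\R^3$, and let $S$ be an embedded sphere of revolution. Let $\nu$ be an axisymmetric Euclidean harmonic function outside $S$ which tends to $0$ at infinity. Define $\lambda$ by
\begin{equation}\label{lam}
d\lambda=\rho(\nu_\rho^2-\nu_z^2)\,d\rho+2\rho\,\nu_\rho\nu_z\,dz,\qquad\lambda\to0\ \text{ at infinity}.
\end{equation}
Then $\lambda=0$ on both components of the axis. If $S$ and $\nu|_S$ are smooth, then $h=e^{2\lambda}(d\rho^2+dz^2)+\rho^2d\varphi^2$ and $\nu$ form a smooth asymptotically flat solution of \eqref{conf}.

Write the data as $\sigma=ds^2+\rho(s)^2d\varphi^2$ and $\nu_0(s)$, with $0\le s\le\ell$. Here $K=-\rho''/\rho>0$, so $\rho'$ decreases from $1$ to $-1$ and has one simple zero. By \eqref{k} there is $\kappa\in(0,1)$ with
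\begin{equation}\label{kappa}
\nu_0'^2\le\kappa K .
\end{equation}
Let $y$ be a H\"older function on $[0,\ell]$, positive inside and zero at the ends. Let $S_y$ be the surface generated by the curve $(\rho(s),z(s))$, where $z(s)=-\int_0^sy$. Let $\lambda_y(s)$ be the boundary value of $\lambda$ when $\nu=\nu_0$ on $S_y$. Replacing $\nu_0$ by $t\nu_0$ multiplies $\lambda$ by $t^2$. So the boundary values $(\sigma,t\nu_0)$ are attained exactly when
\begin{equation}\label{fix}
\rho'^2+y^2=e^{-2t^2\lambda_y}.
\end{equation}

\begin{lemma}\label{wreg}
If $y$ solves \eqref{fix} and $\inf y/\rho>0$, then $S_y$ is a smooth embedding of $\Sigma$.
\end{lemma}

\begin{proof}
Suppose that the embedding is $C^{j+1,\beta}$, which holds for $j=0$. Then $\nabla\nu$ is $C^{j,\beta}$ up to the boundary. Away from the poles, \eqref{lam} and \eqref{fix} show that $\lambda|_S$ and $y$ are $C^{j+1,\beta}$, so one derivative is gained.

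Near a pole write $S$ as a graph $z(x)$, with $x\in\R^2$ and $|x|=\rho$. Along $S$ we have $d\lambda=Q\,\rho\,d\rho$, where
\[
Q=|\nabla_x\nu|^2-\nu_z^2+2\nu_z\,\nabla z\cdot\nabla_x\nu\in C^{j,\beta}.
\]
So $\omega=\lambda/\rho^2=\int_0^1rQ(rx)\,dr$ and $x\cdot\nabla\omega=Q-2\omega$ are both $C^{j,\beta}$. By \eqref{fix} and the lower bound on $y/\rho$, we have $\nabla z=x\,\Theta(\rho^2,\omega)$ with $\Theta$ smooth. Hence $\Delta z\in C^{j,\beta}$, and $z\in C^{j+2,\beta}$.
\end{proof}

\begin{proposition}\label{west}
There are $c_0,C_0>0$, depending only on $(\sigma,\nu_0)$, such that every solution of \eqref{fix} with $0\le t\le1$ and $\inf y/\rho>0$ satisfies $y\ge c_0\rho$ and $\|y\|_{C^{1/4}}\le C_0$.
\end{proposition}

\begin{proof}
Let $\nu$ have boundary values $t\nu_0$, and let $\lambda$ be given by \eqref{lam}. Primes denote $s$-derivatives along the curve, and the metric on $\R^3$ is Euclidean. The length element of the curve is $dl=e^{-\lambda}ds$. Write $(\rho',y)=e^{-\lambda}(\cos\vartheta,\sin\vartheta)$. The unit tangent and exterior normal are $T=(\cos\vartheta,-\sin\vartheta)$ and $N=(\sin\vartheta,\cos\vartheta)$. Write $\nabla\nu=aT+bN$, so that $a=e^\lambda\nu'$. Then \eqref{lam} gives
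\begin{align}
T\lambda&=\rho\bigl((a^2-b^2)\cos\vartheta+2ab\sin\vartheta\bigr)\le\rho a^2/\cos\vartheta\qquad\text{if }\cos\vartheta>0,\label{Tl}\\
N\lambda&=\rho\bigl((b^2-a^2)\sin\vartheta+2ab\cos\vartheta\bigr)\ge-\rho a^2/\sin\vartheta .\label{Nl}
\end{align}
The unknown normal derivative $b$ has dropped out of both bounds.

\emph{Step 1: a lower bound.} Where $\rho'>0$, \eqref{Tl} and \eqref{kappa} give $\lambda'\le\rho\nu'^2/\rho'\le-\kappa\rho''/\rho'$. The same argument applies from the other pole. So $e^{-\lambda}|\rho'|^{-\kappa}$ is non-decreasing from each pole to the zero of $\rho'$. It equals $1$ at the poles, and therefore
\begin{equation}\label{low}
e^{-\lambda}\ge|\rho'|^\kappa,\qquad y^2\ge|\rho'|^{2\kappa}-\rho'^2\ge c\rho^2|\rho'|^{2\kappa}.
\end{equation}
Since $\kappa<1$ and $|\nu'|\le C\rho$, it follows that $\int\nu'^2y^{-1}\,ds\le C$.

\emph{Step 2: the height.} Let $Z=\int y\,ds$, and let $E=\iint\rho|\nabla\nu|^2\,d\rho\,dz$, integrated over the exterior. Regard the boundary values of $\nu$ as a function of $z$, constant beyond the poles, and cut it off within distance $1$ of the smallest solid cylinder containing $S$. Dirichlet's principle and Step 1 give $E\le C(1+Z)$.

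By \eqref{lam}, $\lambda_{\rho\rho}+\lambda_{zz}=-|\nabla\nu|^2$. Apply Green's formula to $\rho$ and $\lambda$ in the half-plane. The axis and infinity contribute nothing, and $N\rho\,dl=y\,ds$. Using \eqref{Nl},
\[
-\int\lambda y\,ds=E-\int\rho\,N\lambda\,dl\le E+\int\rho^2\nu'^2y^{-1}\,ds\le C(1+Z).
\]
Since $-\lambda\ge\log y$, Jensen's inequality gives $Z\log(Z/\ell)\le C(1+Z)$. So $Z\le C$.

\emph{Step 3: a Lipschitz bound.} The length $\int e^{-\lambda}ds$ is now bounded. By the monotonicity in Step 1, $e^{-\lambda}\le C$ where $|\rho'|\ge\frac14$. On these two caps $|dz/d\rho|\le C$. Where $|\rho'|\le\frac34$, \eqref{low} gives $|d\rho/dz|\le C$. It also shows that $z$ decreases by a definite amount on each $s$-interval of definite length. Thus the surfaces $S$ bound uniformly Lipschitz domains.

\emph{Step 4: a H\"older bound.} On such domains $\|\nabla\nu\|_{L^p(S)}\le C\|\nu\|_{W^{1,p}(S)}$ for all $p>2$ close enough to $2$, see \cite{DK}. Choose $p$ so that also $(p-1)\kappa<1$. Then the right side is bounded, since by \eqref{low}
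\[
\int|a|^p\rho\,dl\le C\int|\rho'|^{-(p-1)\kappa}\,ds\le C .
\]
Since $|\nabla\lambda|=\rho|\nabla\nu|^2$, the oscillation of $\lambda$ on a band $s_1\le s\le s_2$ is at most $C(\text{area of the band})^{1-2/p}$. This shows first that $|\lambda|\le C$ on $S$, and then that $\lambda$ is uniformly H\"older in $s$. By \eqref{fix} so is $y$. Hence $S$ and $\nu|_S$ are uniformly $C^{1,\beta}$ for some $\beta>0$, and $|\nabla\nu|\le C$. So $\lambda$ is uniformly Lipschitz in $s$, and $y$ is bounded in $C^{1/2}$. Finally $y\ge c_0\rho$ holds near the zero of $\rho'$ because $\lambda\le C$, and elsewhere by \eqref{low}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ext}]
Put $\epsilon=c_0/2$. Let $\mathcal Y$ be the closed convex set of $y\in C^{1/4}[0,\ell]$ with $y\ge\epsilon\rho$ and $y(0)=y(\ell)=0$. Define
\[
W(t,y)=\rho^{-2}\bigl(e^{-2t^2\lambda_y}-\rho'^2\bigr),\qquad \mathcal T_t(y)=\rho\,\max\bigl(W(t,y),\epsilon^2\bigr)^{1/2}.
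\]
On bounded subsets of $\mathcal Y$, the Schauder estimates bound $\nabla\nu$ in $C^{1/4}$ up to $S_y$. So $|\lambda_y'|\le C\rho$, and $\lambda_y'/\rho$ depends continuously on $y$ in the uniform norm. As $\lambda_y$ vanishes at both ends, $W$ is also continuous in the uniform norm. Moreover $\mathcal T_t(y)$ is bounded in $C^{1/2}$ on bounded sets. Thus $\mathcal T:[0,1]\times\mathcal Y\to\mathcal Y$ is continuous and compact.

Consider the relatively open set
\[
\mathcal U=\{(t,y):\ \inf W(t,y)>\epsilon^2,\ \|y\|_{C^{1/4}}<C_0+1\}.
\]
A fixed point in $\overline{\mathcal U}$ solves \eqref{fix}, so it lies in $\mathcal U$ by Proposition \ref{west}. The map $\mathcal T_0$ is constant, with value $\sqrt{1-\rho'^2}$, so its Leray--Schauder index on the slice $t=0$ of $\mathcal U$ is $1$. By homotopy invariance, \eqref{fix} has a solution for $t=1$. It is smooth by Lemma \ref{wreg}.

The corresponding Weyl metric has the required boundary values. In the metric $h$, the principal curvature of the boundary along the parallels is $y/\rho>0$. Lemma \ref{convex} applies equally to exterior solutions, with $N$ pointing towards infinity. It shows that the boundary has positive mean curvature with respect to $g$.
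\end{proof}

\section{Appendix}

Here we prove the estimate for positive tensors on a surface used in \S3. We begin with an elementary fact about almost monotone maps.

\begin{lemma}\label{mono}
Let $q:B_s\subset\R^2\to\R^2$ be $C^1$, with $Dq=S+E$, where $S$ is symmetric and non-negative and $|E|\le\kappa$. Then for $r<s$,
\[
\osc_{B_r}q\le\frac C{s-r}\int_{B_s}|S|+C\kappa s .
\]
\end{lemma}

\begin{proof}
Let $\bar q$ be the mean of $q$ on $B_s$, and fix $x\in B_r$. We have $\langle q(y)-q(x),y-x\rangle\ge-\kappa|y-x|^2$. Consider the sector of points $y$ with $|y-x|<s-r$ for which $y-x$ makes an angle at most $\pi/3$ with $q(x)-\bar q$. On this sector
\[
\tfrac12|q(x)-\bar q|-\kappa s\le|q(y)-\bar q|\le C\int_{B_s}\frac{|Dq(z)|}{|y-z|}\,dz .
\]
Averaging over the sector gives the result.
\end{proof}

\begin{proposition}\label{cod}
Let $A$ be a smooth positive definite symmetric tensor on a closed surface $(\Sigma,\sigma)$, with
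\[
\Lambda^{-1}\le\det A\le\Lambda,\qquad|\dv A-d\tr A|\le\Lambda,\qquad\int_\Sigma\tr A\le\Lambda .
\]
\begin{enumerate}
\item[(a)] There are $\alpha\in(0,1)$ and $C$ such that $\int_{B_r}\tr A\le Cr^{1+\alpha}$ for every disc of radius $r$.
\item[(b)] If also $\|\det A\|_{C^\beta}\le\Lambda$ for some $\beta\in(0,1)$, then $\|A\|_{C^\theta}\le C$ for some $\theta>0$.
\end{enumerate}
The constants depend only on $\Lambda$, on $\beta$ in (b), and on $\sigma$. They are uniform for $\sigma$ in a $C^\infty$-compact set.
\end{proposition}

\begin{proof}
We use standard facts about the Beltrami equation, for which see \cite{AIM}. Work in normal coordinates $x=(x^1,x^2)$ on a small disc $B_R$ centered at $o\in\Sigma$.

\emph{Step 1: a primitive of $A$.} Define a smooth $1$-form $p$ by $p(o)=0$ and $\nabla_Tp=A(T,\cdot)$ along each radial geodesic, with tangent $T$. Put $P(v)=\nabla_vp-A(v,\cdot)$. Along the geodesic $t\mapsto tx$ we have $T=x$, and $J=tv$ is a Jacobi field. Commuting derivatives gives
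\[
\nabla_T\bigl(P(J)\bigr)=\Rm_\sigma(T,J)\,p-(d^\nabla A)(T,J).
\]
In dimension two, $|d^\nabla A|$ is bounded by $C|\dv A-d\tr A|$. Hence $|P_x(v)|\le C(1+m(|x|))\,|x\wedge v|$, where $m(r)=\sup_{B_r}|p|$. The Christoffel symbols are $O(|x|)$, and $\Gamma^k_{22}=O(|x^1|)$ because the $x^2$-axis is a geodesic. Therefore
\begin{equation}\label{Dp}
\p_jp_i=A_{ij}+E_{ij},\qquad|E_{ij}|\le C\bigl(1+m(|x|)\bigr)|x|,\qquad|E_{22}|\le C\bigl(1+m(|x|)\bigr)|x^1| .
\end{equation}
Lemma \ref{mono} gives $m(r)\le C(s-r)^{-1}+CR^2(1+m(s))$ for $r<s\le R$. Fix $R$ with $CR^2\le\frac14$, and iterate along the radii $(1-2^{-j})R$. This gives $m(R/2)\le C$. After halving $R$, we may drop the factor $1+m$ from \eqref{Dp}.

\emph{Step 2: a Beltrami equation.} Let $w$ be an orientation-preserving conformal map from $(B_R,A)$ onto the unit disc $\mathbb D$, with $w(o)=0$. We regard $x$ and $p$ as functions of $w$. Put
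\[
a=\sqrt{\det A(o)},\qquad D=a^{-1}\sqrt{\det(A_{ij})},\qquad F=x^1+i\,p_2/a .
\]
The Hodge star of $A$ satisfies $\sqrt{\det(A_{ij})}\,{*dx^1}=A_{21}dx^1+A_{22}dx^2$. So by \eqref{Dp},
\[
dF=(1+ie_1)\,dx^1+iD\,{*dx^1}+ie_2\,x^1dx^2,
\]
with $e_1,e_2$ real, $|e_1|\le C|x|$ and $|e_2|\le C$. Separating the $dw$ and $d\bar w$ parts, we find
\begin{equation}\label{belt}
|F_{\bar w}-\mu F_w|\le C|x^1|\,|\nabla_wx^2|,\qquad|\mu|=\frac{|1-D+ie_1|}{|1+D+ie_1|}\le k_0<1 .
\end{equation}

The same holds in every rotated system of normal coordinates, with the same $w$. In particular it holds for $G=x^2-ip_1/a$. Since $x^1=\operatorname{Re}F$ and $x^2=\operatorname{Re}G$, we may decrease $R$ so that the pair $\mathbf F=(F,G)$ satisfies $|\mathbf F_{\bar w}|\le k_1|\mathbf F_w|$ with $k_1<1$. The $L^{2+\epsilon}$ norm of the Beurling transform tends to $1$ as $\epsilon\to0$. Applying this to a cut-off of the bounded map $\mathbf F$, we conclude that $\nabla_wx$ is bounded in $L^{2+\epsilon}$ on compact subsets of $\mathbb D$, for a uniform $\epsilon>0$. Since $|x^1|\le|F|$, \eqref{belt} now takes the form
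\begin{equation}\label{belt2}
F_{\bar w}-\mu F_w=bF,\qquad b\ \text{ bounded in }L^{2+\epsilon}_{\mathrm{loc}}(\mathbb D).
\end{equation}

\emph{Step 3: normalization.} The Dirichlet energy of $x(w)$ is at most $C\int\tr A\le C$. We claim that $w(\overline{B_{R/2}})\subset\mathbb D_\varrho=\{|w|<\varrho\}$ for a uniform $\varrho\in(\frac12,1)$. Indeed, by the Courant--Lebesgue lemma, a point close enough to $\p\mathbb D$ is separated from $0$ by a cross-cut whose image under $x$ has length less than $R/2$. This image ends on $\p B_R$, so it misses the connected set $\overline{B_{R/2}}$. This proves the claim. In particular $|F|\ge R/2$ somewhere in $\mathbb D_\varrho$.

On the axis $x^1=0$ we have $\p_2p_2=A_{22}>0$. So $F$ vanishes only at $w=0$, where it is an orientation-preserving local diffeomorphism.

\emph{Step 4: proof of (a).} Let $\mathbb D'=\mathbb D_{(1+\varrho)/2}$. After decreasing $\epsilon$, the equation $\xi_{\bar w}-\mu\xi_w=b$ has a solution on $\mathbb D'$ which is bounded in a H\"older norm. By \eqref{belt2} and Sto\"\i low factorization,
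\[
F=e^\xi\,\chi\,\Psi(\chi).
\]
Here $\chi:\mathbb D'\to\mathbb D$ is a quasiconformal homeomorphism with coefficient $\mu$ and $\chi(0)=0$, and $\Psi$ is holomorphic and bounded. By Step 3, $\Psi$ has no zeros, and $|\Psi|\ge c$ at some point of $\chi(\mathbb D_\varrho)$. By Mori's theorem, $\chi(\mathbb D_\varrho)$ lies in a fixed compact subset of $\mathbb D$, and $c|w|^Q\le|\chi(w)|\le C|w|^{1/Q}$ with $Q=(1+k_0)/(1-k_0)$. Harnack's inequality for $\log(C/|\Psi|)$ gives $|\Psi|\ge c$ on $\chi(\mathbb D_\varrho)$. Hence
\begin{equation}\label{two}
c|w|^Q\le|F(w)|\le C|w|^{1/Q}\qquad\text{on }\mathbb D_\varrho ,
\end{equation}
for every choice of normal coordinates at $o$.

Now take any $x\in B_{R/2}$. Rotate the coordinates so that $p_2=0$ at this point. Then \eqref{two} gives $|x|\ge c|w|^Q$. Rotate them instead so that $p_1=0$ there. Then \eqref{two} gives $|p|\le C|w|^{1/Q}$. Thus $|p|\le C|x|^\alpha$ with $\alpha=Q^{-2}$. Integrating the trace of \eqref{Dp} over $B_r$ and using the divergence theorem proves (a).

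\emph{Step 5: proof of (b).} Now $|\mu|\le C|x|^\beta$, and $x(w)$ is uniformly H\"older on $\mathbb D'$ by Step 2. So $\mu/w$ is bounded in $L^{2+\epsilon}(\mathbb D')$ for small $\epsilon$, and $\eta_{\bar w}-\mu\eta_w=\mu/w$ has a solution bounded in a H\"older norm. The function $we^\eta$ solves the homogeneous Beltrami equation. As in Step 4, $we^\eta=\chi\,\Psi_0(\chi)$, with $\Psi_0$ holomorphic, bounded, and bounded away from $0$ on $\chi(\mathbb D_\varrho)$. Therefore
\[
F/w=e^{\xi+\eta}\,(\Psi/\Psi_0)(\chi)
\]
is bounded away from $0$, and bounded in $C^\theta(\mathbb D_\varrho)$ for some $\theta>0$.

The rotation argument of Step 4 now gives $|x|\ge c|w|$. Also $x$ and $p$ agree with bounded real-linear functions of $w$ up to $O(|w|^{1+\theta})$. Since $Dp(o)=A(o)$, it follows that
\[
|A(o)|\le C,\qquad p(x)=A(o)x+O(|x|^{1+\theta}).
\]
Finally let $o'$ be a point at small distance $r$ from $o$. Integrating \eqref{Dp} over the geodesic disc $B_r(o')$ shows that the mean of $A$ on this disc is $A(o)+O(r^\theta)$. The same argument with center $o'$ shows that it is $A(o')+O(r^\theta)$. As $A$ is bounded, the change of chart contributes only $O(r)$. This proves (b).
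\end{proof}

\end{document}
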